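\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mf g}
\newcommand{\h}{\mf h}
\newcommand{\n}{\mf n}
\newcommand{\m}{\mf m}
\newcommand{\kk}{\mf k}
\newcommand{\tk}{\mf t}
\newcommand{\osp}{\mf{osp}}
\newcommand{\gl}{\mf{gl}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\bO}{\mathbf{\Omega}}
\newcommand{\bS}{\mathbf S}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

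\begin{document}

\title[Nahm's equations and branching laws]
{Nahm's equations and branching laws for Lie superalgebras and affine cosets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an admissible restriction of an irreducible highest weight module to a
compatible subalgebra has a canonical filtration with completely reducible layers. It is the
monodromy filtration of an operator of Casimir type. The theorem applies to symmetrizable
Kac--Moody algebras, to basic Lie superalgebras such as $\osp(M|2n)$, and to their
affinizations, for arbitrary complex highest weights. For an affine Lie algebra it covers the
coset by every semisimple subalgebra at every level. It expresses Loewy lengths through Jordan
blocks of Sugawara operators, in particular for the conformal embeddings that are not
completely reducible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
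\tableofcontents

\section{Introduction}

\subsection{}\label{sec:classical}
One of the main uses of irreducible characters is to decompose a module under a subalgebra.
For a finite dimensional module $L$ over a semisimple Lie algebra $\g$ and a semisimple
subalgebra $\kk$, this takes two steps.
\begin{enumerate}
\item The characters determine the composition factors of $L$ over $\kk$.
\item Weyl's unitary trick shows that $L$ is the direct sum of these factors.
\end{enumerate}
The same two steps apply to integrable modules over affine Lie algebras, and they underlie the
coset construction of Goddard, Kent and Olive \cite{GKO}.

\subsection{}\label{sec:difficulties}
The first step has been extended very far. Irreducible characters in category $O$ are given by
Kazhdan--Lusztig polynomials \cite{KL,BB1,BK}. Cheng, Lam and Wang \cite{CLW1} obtained them
by super duality in a parabolic category $O$ of the ortho-symplectic Lie superalgebras, and the
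full category $O$ was then treated in \cite{CLW2,BW}. The second step meets several obstacles.
\begin{enumerate}
\item The contravariant Hermitian form is usually indefinite, and it does not exist when the
highest weight is not real.
\item Complete reducibility fails. This is familiar for Lie superalgebras. For restrictions
in category $O$ see \cite{Ko,KOSS}.
\item It fails even for conformal embeddings of affine vertex algebras. Adamovi\'c, Kac,
M\"oseneder Frajria, Papi and Per\v se established it for many families \cite{A1}, found
counterexamples \cite{A2}, and left the decomposition of further counterexamples as an open
problem \cite{A3}.
\item For translation functors, geometry provides a substitute in the form of weight
filtrations (cf.\ \cite{BB2}). We know of no such geometry for a general subalgebra of an
affine Lie superalgebra.
\end{enumerate}

\subsection{}
The goal of this paper is to supply the second step in this generality. The answer is that all
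failure of complete reducibility is accounted for by one nilpotent operator.

Recall the \emph{monodromy filtration} $M$ of a nilpotent operator $N$. One gives the vectors
$v,Nv,\dots,N^rv$ of a Jordan block the degrees $r,r-2,\dots,-r$, and $M_j$ is spanned by the
vectors of degree at most $j$. Equivalently,
\begin{equation}\label{eq:M}
M_j=\sum_{i\ge\max(0,-j)}\ker N^{i+j+1}\cap\im N^i .
\end{equation}
We apply this to modules one weight space at a time.

Let $\g$ be a symmetrizable Kac--Moody algebra, a basic Lie superalgebra, or the affinization
of a simple one. Let $\kk=\kk_-\oplus\tk\oplus\kk_+$ be a compatible subalgebra with a
quasi-Casimir operator $\Omega=\sum_aw_af_ae_a$. Here $f_a$ and $e_a$ are dual bases of $\kk_-$
and $\kk_+$, and $w_a>0$. The precise definitions are in Section~\ref{sec:sub}. We do not
require $\Omega$ to commute with $\kk$, even after adding terms from $\tk$. Our main result
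(Theorem~\ref{thm:main} and Proposition~\ref{prop:loewy}) is the following.

\medskip
\noindent\textbf{Main Theorem.} \emph{Let $L$ be an irreducible highest weight $\g$-module that
is admissible for $\kk$, and let $N$ be the nilpotent part of $\Omega$ on $L$.}
\begin{enumerate}
\item \emph{The monodromy filtration of $N$ consists of $\kk$-submodules, and its layers are
completely reducible. It depends only on the $\kk$-module structure of $L$.}
\item \emph{A direct summand on which $N^r\ne0=N^{r+1}$ has Loewy length exactly $2r+1$.}
\end{enumerate}
\medskip

The subalgebra need not be a Levi subalgebra or the fixed point set of an automorphism. In a
Kac--Moody algebra one may take any subalgebra that contains the Cartan subalgebra and is stable
under the compact involution.

\subsection{}
The principal application is to cosets. Let $\g$ be a simple Lie algebra and $\kk$ any
semisimple subalgebra. The theorem applies to the restriction to $\wh\kk$ of every irreducible
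ordinary $\wh\g$-module, such as the simple affine vertex algebra. The level is an arbitrary
complex number, and it may be critical for $\g$ or for some factors of $\kk$. The operator $N$
is the nilpotent part of the Sugawara zero mode of $\kk$. The same holds for affine Lie
superalgebras (Theorem~\ref{thm:coset}).

For a conformal embedding, write $\kk=\kk_>\oplus\kk_<$ according to the signs of the shifted
levels. We show that $\wh\kk$, $\wh\kk_>$ and $\wh\kk_<$ define the same filtration of $L$, and
hence the same Loewy length (Theorem~\ref{thm:conformal}). This applies to the counterexamples
mentioned in \ref{sec:difficulties}(3).

\subsection{}
The proof is a version of the unitary trick, and it uses only linear algebra and ordinary
differential equations. We first construct a positive definite Hermitian metric on $L$. It is
not contravariant. Instead, the operators $f_a+\zeta e_a^*$ and $e_a-\zeta f_a^*$ define, after
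rescaling, a family of actions of $\g$ on $L$. This property passes to subalgebras. We then let
the metric evolve by a flow attached to $\kk$. Along the flow, $\Omega$ satisfies Nahm's
equations. At infinite time $L$ degenerates to $\gr^ML$, and in the limit metric the singular
vectors are the orthogonal complement of the image of $\kk_-$. This gives complete reducibility.

Several ideas come from elsewhere. The construction of the metric rests on Kostant's Laplacian
\cite{Kos,GL}. That an indefinite invariant form should be governed by a Hodge structure is the
point of view of Schmid and Vilonen \cite{SV}, and K\"ahler identities in an indefinite setting
were used by Beem and Garner \cite{BG} for semi-infinite cohomology. The opposite treatment of
the two halves of the even part of a Lie superalgebra is modeled on Gaiotto and Witten
\cite{GW}. For the spectral parameter in Nahm's equations see \cite{Hi}. The relation between
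growth of norms and monodromy filtrations is due to Schmid \cite{Sch} and Simpson \cite{Si};
see also Kronheimer \cite{Kr}. Our comparison with a model solution follows the method of
\cite{Si,SS}. We prove everything that we need from this circle of ideas.

\subsection{}
A very special case of the Main Theorem is the semisimplicity conjecture of Vogan, which is
equivalent to the Kazhdan--Lusztig conjecture \cite{V}. So the argument also reproves the
theorem on which the character formula of \cite{CLW1} rests, without $D$-modules or Soergel
bimodules \cite{EW} (Corollary~\ref{cor:vogan}).

The results have limits. We do not give a formula for the multiplicities in the individual
layers, and we do not classify the indecomposable summands. For a Lie superalgebra, the
subalgebra must respect the splitting of the even part into the ideals on which the invariant
form is positive and negative. For $D(2,1;\alpha)$ we assume that $\alpha$ is real.

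\subsection{}
The paper is organized as follows. Section~\ref{sec:algebras} introduces the algebras and their
subalgebras. The metric is constructed in Section~\ref{sec:metric}, and the flow is studied in
Section~\ref{sec:nahm}. The Main Theorem is proved in Section~\ref{sec:branching}, and it is
applied to cosets and conformal embeddings in Section~\ref{sec:cosets}.

All vector spaces are complex. Modules are $\Z_2$-graded, tensor products follow the sign rule,
and $[\,,\,]$ is the supercommutator. A Hermitian space is positive definite, $X^*$ is the
ordinary adjoint of $X$, and $\|X\|^2=\tr X^*X$. We write $\{X,Y\}=XY+YX$.

\section{Lie superalgebras with a compact structure}\label{sec:algebras}

In this section we describe the pairs $\kk\subset\g$ to be considered, and we compute Kostant's
Laplacian in the form that we need.

\subsection{The setting}\label{sec:setting}
We consider a Lie superalgebra $\g=\n_-\oplus\h\oplus\n_+$ with the following properties.
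\begin{itemize}
\item[(A1)] The subalgebra $\h$ is finite dimensional, even and abelian, and it acts
diagonalizably. It has a real form $\h_\R$ on which all roots are real. There is $z\in\h_\R$
such that $\n_-$, $\h$ and $\n_+$ are the sums of the negative, zero and positive eigenspaces of
$\mathrm{ad}\,z$. The eigenspaces with eigenvalues in a bounded interval have finite total
dimension.
\item[(A2)] There is an even nondegenerate supersymmetric invariant form $(\,,\,)$, real on
$\h_\R$. Let $f_a\in\n_-$ and $e_a\in\n_+$ be bases of homogeneous root vectors, of weights
$-\alpha_a$ and $\alpha_a$, with $(e_a,f_b)=\delta_{ab}$. There is a real $\rho\in\h^*$ such
that the operator acting on vectors of weight $\mu$ by $(\mu+2\rho,\mu)+2\sum_af_ae_a$ commutes
with $\g$ on every highest weight module.
\item[(A3)] There are an antilinear automorphism $\tau$ of $\g$, equal to $-1$ on $\h_\R$, and
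an $\h$-stable decomposition $\n_-=\m^+\oplus\m^-\oplus\m^\circ$. Here $\m^\circ$ is the odd
part, and $\m^\pm$ are commuting even subalgebras. Put $\sigma=-\tau$ on $\m^+$ and
$\sigma=\tau$ on $\m^-\oplus\m^\circ$. Then $(\sigma x,y)$ is a positive definite Hermitian form
on $\n_-$, for which the three summands are orthogonal.
\end{itemize}
A vector in one of the three summands is called \emph{pure}, of type $+$, $-$ or $\circ$. We
always choose the $f_a$ to be pure and orthonormal, so that $e_a=\sigma f_a$.

\subsection{Examples}\label{sec:examples}
The axioms are preserved by finite direct sums, and they hold in the following cases.

(a) Let $\g$ be a symmetrizable Kac--Moody algebra, $\tau$ its compact involution, and
$\m^+=\n_-$. Then (A2) and (A3) are \cite[Theorems 2.6 and 11.7]{K2}.

(b) Let $\g$ be a reductive Lie algebra, $\gl(m|n)$, or a basic simple Lie superalgebra
\cite{K1}, with $\alpha$ real in the case of $D(2,1;\alpha)$. The invariant form can be chosen
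real on $\h_\R$. Then $\g_{\bar0}=\g^+\oplus\g^-$ is an orthogonal sum of ideals, the form being
positive definite on $\h_\R\cap\g^+$ and negative definite on $\h_\R\cap\g^-$. For $\osp(M|2n)$
the two ideals are $\mf{so}(M)$ and $\mf{sp}(2n)$.

Let $\tau$ be the conjugation of $\g_{\bar0}$ with respect to a compact form containing
$i\h_\R$. This compact form generates a relatively compact subgroup of
$\mathrm{Sp}(\g_{\bar1})$, which lies in a conjugate of the compact symplectic group. Hence
$\tau$ extends antilinearly to $\g_{\bar1}$, compatibly with the action of $\g_{\bar0}$, so that
$(\tau x,\tau y)=\ov{(x,y)}$, and $(\tau x,x)>0$ for odd $x\ne0$. The bracket of two odd
elements is determined by the action and the invariant form. So $\tau$ is an automorphism of
$\g$. The axioms hold with $\m^\pm=\n_-\cap\g^\pm$, for any $\tau$-stable Cartan subalgebra and
any regular $z$.

(c) Let $\g$ in (b) be simple, and let $\wh\g=\g[t,t^{-1}]\oplus\C K\oplus\C d$. Write
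$x_n=x\otimes t^n$, and put $\tau(x_n)=(\tau x)_{-n}$, $\tau K=-K$ and $\tau d=-d$. Let $\m^\pm$
be the intersection of $\g^\pm[t^{-1}]$ with the negative part of $\wh\g$. Then (A3) follows
from (b), and (A2) is the Sugawara construction.

\subsection{Kostant's Laplacian}
Let $|a|$ be the parity of $f_a$, put $\ep_{ab}=(-1)^{(|a|+1)|b|}$, and write
\[
[f_a,f_b]=\sum_kc_{ab}^kf_k,\qquad [e_b,e_a]=\sum_k\tilde c_{ab}^ke_k .
\]
Let $\F=\bigoplus_i\F^i$ be the free supercommutative algebra on generators $x_a$, of weight
$-\alpha_a$ and parity $|a|+1$. Put $y_a=\partial/\partial x_a$, and give $\F$ the Hermitian
product for which $\|1\|=1$ and $x_a^*=y_a$. Let $V$ be a weight module in which each vector is
killed by almost all $e_a$. The differentials of $\n_-$-homology and $\n_+$-cohomology act on
$\F\otimes V$ by
\begin{align*}
\partial&=\sum_ay_af_a+\partial_0,&
\partial_0&=-\tfrac12\sum_{a,b,k}\ep_{ab}\,c_{ab}^k\,x_ky_ay_b,\\
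\delta&=\sum_ax_ae_a+\delta_0,&
\delta_0&=-\tfrac12\sum_{a,b,k}\ep_{ab}\,\tilde c_{ab}^k\,x_bx_ay_k .
\end{align*}
They satisfy $\partial^2=\delta^2=0$.

\begin{lem}\label{lem:kostant}
\begin{itemize}
\item[(i)] On $\F_{-\beta}\otimes V_\mu$ we have
$\{\partial,\delta\}=\sum_af_ae_a+(\mu,\beta)+\{\partial_0,\delta_0\}$. This uses only
\textup{(A1)} and the invariant form.
\item[(ii)] If $V$ has highest weight $\la$, then $\{\partial,\delta\}$ acts on
$(\F\otimes V)_{\la-\beta}$ by the scalar
$\kappa_\beta(\la)=(\la+\rho,\beta)-\frac12(\beta,\beta)$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\xi=\sum y_af_a$ and $\eta=\sum x_ae_a$. Then
\[
\{\xi,\eta\}=\sum_af_ae_a+\sum_{a,b}\ep_{ab}\,x_by_a[e_b,f_a].
\]
The components of the brackets in $\h$ contribute $(\mu,\beta)$. By invariance of the form, the
components in $\n_+$ and $\n_-$ contribute
\[
\sum\ep_{ab}\,c_{ab}^k\,x_ky_ae_b\qquad\text{and}\qquad
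\sum(-1)^{|a||b|}\tilde c_{ab}^k\,x_ay_kf_b .
\]
These are $-\{\partial_0,\eta\}$ and $-\{\delta_0,\xi\}$. This proves (i).

Let $T$ act on $\F_{-\beta}$ by $\{\partial_0,\delta_0\}-\kappa_\beta(0)$. By (i) and (A2), we
have $\{\partial,\delta\}=\kappa_\beta(\la)+T\otimes1$ on $(\F\otimes V)_{\la-\beta}$. Hence
$T\otimes1$ commutes with $\delta$. As $T$ commutes with $\delta_0$, we get
$\sum_a[T,x_a]e_a=0$ on every highest weight module. Testing on $f_bv$, where $v$ is a highest
weight vector with $(\la,\alpha_b)\ne0$, gives $[T,x_b]=0$. Since $T1=0$, we conclude that
$T=0$.
\end{proof}

Say that a triple $(a,b,k)$ is of the \emph{first kind} if the types of $f_a,f_b,f_k$ are
\[
(+,+,+),\quad(+,\circ,\circ),\quad(\circ,+,\circ)\quad\text{or}\quad(\circ,\circ,-).
\]
Triples of the \emph{second kind} are obtained by exchanging $+$ and $-$. For all other triples
both structure constants vanish. Applying $\tau$ to $[f_a,f_b]$ in each case gives
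\begin{equation}\label{eq:signs}
\tilde c_{ab}^k=\pm\,\ov{c_{ab}^k},
\end{equation}
with the upper sign for the first kind and the lower sign for the second.

\subsection{Subalgebras}\label{sec:sub}
A $\tau$-stable subalgebra $\kk=\kk_-\oplus\tk\oplus\kk_+$, with $\tk\subset\h$ and
$\kk_\pm\subset\n_\pm$, is \emph{compatible} if $\kk_-$ is spanned by pure vectors and $\kk$
satisfies (A1) for some $z_\kk\in\tk\cap\h_\R$. A highest weight $\g$-module is
\emph{admissible} for $\kk$ if, for every $c\in\R$, the eigenspaces of $z_\kk$ whose eigenvalues
have real part at least $c$ have finite total dimension.

Let now $f_a$ be an orthonormal basis of $\kk_-$ consisting of pure vectors of $\tk$-weights
$-\alpha_a$, and let $e_a=\sigma f_a$. We call
\[
\Omega=\sum_aw_af_ae_a,\qquad w_a>0,
\]
a \emph{quasi-Casimir operator} if there are affine functions $\gamma_a$ on $\tk^*$, with real
coefficients, such that
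\begin{equation}\label{eq:quasi}
[\Omega,e_a]v=\gamma_a(\mu)\,e_av
\end{equation}
for every vector $v$ of $\tk$-weight $\mu$ in every highest weight $\g$-module.

\begin{lem}\label{lem:quasi}
Let $\kk$ be compatible, and let the form be nondegenerate on $\tk$. If $\kk$ is finite
dimensional or purely even, then $\sum_af_ae_a$ is a quasi-Casimir operator for a suitable
basis.
\end{lem}

\begin{proof}
Put $\Omega=\sum f_ae_a$. If $\kk$ is finite dimensional, its Casimir element is $2\Omega$ plus
a real quadratic function of the weight. This gives \eqref{eq:quasi}.

Let $\kk$ be even, and form the operators $\partial,\delta$ for $\kk$. By \eqref{eq:signs}, the
operator $\{\partial_0,\delta_0\}$ equals $\pm\partial_0\partial_0^*$ on the part of $\F^1$ of
type $\pm$, and it preserves this part. So we can choose the basis such that it multiplies $x_a$
by a real number $\theta_a$. Apply the identity
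$\delta\{\partial,\delta\}=\{\partial,\delta\}\delta$ to $1\otimes v$. By
Lemma~\ref{lem:kostant}(i) we get
$e_a\Omega v=\big(\Omega+(\mu+\alpha_a,\alpha_a)+\theta_a\big)e_av$.
\end{proof}

\section{Harmonic metrics on irreducible modules}\label{sec:metric}

In this section we construct the metric on the irreducible module $L(\la)$, one weight space at
a time. The inductive step is a lemma of linear algebra.

\subsection{Extending a complex}

\begin{lem}\label{lem:extend}
Let $C_1,C_2,\dots$ be finite dimensional Hermitian spaces, almost all zero, with maps
$\partial:C_{i+1}\to C_i$ and $\delta:C_i\to C_{i+1}$. Let $\kappa\in\C$. Suppose that,
identically in $\zeta$, we have $(\partial+\zeta\delta^*)^2=0$ on $C_i$ for $i\ge3$, and
\begin{equation}\label{eq:kahler}
\{\partial+\zeta\delta^*,\ \delta-\zeta\partial^*\}=\kappa-\zeta^2\ov\kappa
\end{equation}
on $C_i$ for $i\ge2$. Then there are a Hermitian space $C_0$, a surjection
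$\partial:C_1\to C_0$ and an injection $\delta:C_0\to C_1$ such that \eqref{eq:kahler} holds on
$C_1$.
\end{lem}

\begin{proof}
Equation \eqref{eq:kahler} says that $\{\partial,\delta\}=\kappa$ and
$\{\partial,\partial^*\}=\{\delta,\delta^*\}$. So we may multiply $\delta$ and $\kappa$ by a
number of modulus one and assume that $\kappa\ge0$. Put $A=\frac12(\partial+\delta^*)$ and
$B=\frac12(\partial-\delta^*)$, so that $\partial=A+B$ and $\delta=A^*-B^*$. Then
$A^2=B^2=\{A,B\}=0$ on $C_i$ for $i\ge3$, and \eqref{eq:kahler} is equivalent to
\begin{equation}\label{eq:AB}
\{A,B^*\}=0,\qquad\{A,A^*\}-\{B,B^*\}=\kappa .
\end{equation}

Let $i$ be maximal with $C_i\ne0$, and suppose that $i\ge2$. Choose a unit vector $x\in C_i$
with $B^*Bx=tx$, where $t\ge0$. Since $A^*x=B^*x=0$, we have
\[
A^*Ax=(\kappa+t)x,\qquad A^*Bx=B^*Ax=0 .
\]
If $i\ge3$, then \eqref{eq:AB} on $C_{i-1}$ gives also
\[
A^*ABx=(\kappa+t)Bx,\qquad B^*ABx=-tAx .
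\]
Thus the span of $x,Ax,Bx,ABx$, the last vector being omitted if $i=2$, is stable under
$A,B,A^*,B^*$. So is its orthogonal complement. By induction, $\bigoplus C_i$ is an orthogonal
sum of such pieces and of lines in $C_1$ killed by $A^*$ and $B^*$. It suffices to treat each
piece that meets $C_1$.

(1) \emph{A line spanned by a unit vector $y\in C_1$.} If $\kappa=0$, take $C_0=0$. Otherwise
let $C_0$ be spanned by a unit vector $c$, and put $Ay=\sqrt\kappa\,c$ and $By=0$.

(2) \emph{A piece with $i=2$ and $t>0$.} Its part in $C_1$ has the orthonormal basis
$a=Ax/\sqrt{\kappa+t}$, $b=Bx/\sqrt t$. Let $C_0$ be spanned by a unit vector $c$, and put
\[
Aa=Bb=0,\qquad Ab=\sqrt{\kappa+t}\,c,\qquad Ba=-\sqrt t\,c .
\]
On $C_1$ we then have $\{A,A^*\}=\kappa+t$, $\{B,B^*\}=t$ and $\{A,B^*\}=0$.

(3) \emph{A piece with $i=2$ and $t=0$, or with $i=3$.} Its part in $C_1$ is spanned by $Ax$ or
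by $ABx$, respectively. On this vector $AA^*=\kappa+t$, $BB^*=t$ and $AB^*=0$. Take $C_0=0$.

In each case \eqref{eq:AB} holds on $C_1$, and both $A+B$ and $A-B$ map $C_1$ onto $C_0$.
\end{proof}

\subsection{The metric}
For $-1<\zeta<1$ and a pure vector $f$, let $m_f(\zeta)$ be $1+\zeta$, $1-\zeta$ or
$\sqrt{1-\zeta^2}$, according as $f$ has type $+$, $-$ or $\circ$. Write $m_a=m_{f_a}$. Then
\begin{equation}\label{eq:m}
m_a(\zeta)m_a(-\zeta)=1-\zeta^2,\qquad
\frac{m_a(\zeta)m_b(\zeta)}{m_k(\zeta)}=1\pm\zeta,
\end{equation}
with the same signs as in \eqref{eq:signs}. For a weight $\mu$ put
\[
\mu_\zeta=\frac{\mu-\zeta^2\ov\mu}{1-\zeta^2}.
\]
If $\beta$ is real, then $(\mu-\beta)_\zeta=\mu_\zeta-\beta$. If $\gamma$ is an affine function
with real coefficients, then
\begin{equation}\label{eq:affine}
(1-\zeta^2)\gamma(\mu_\zeta)=\gamma(\mu)-\zeta^2\ov{\gamma(\mu)} .
\end{equation}

\begin{thm}\label{thm:metric}
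Let $\la\in\h^*$ and $L=L(\la)$. There is a Hermitian metric on $L$, for which different weights
and parities are orthogonal, with the following property. For all $\zeta\in(-1,1)$ outside a
countable set, there is an action $\pi_\zeta$ of $\g$ on the space $L$, isomorphic to
$L(\la_\zeta)$, such that $L_\mu$ has weight $\mu_\zeta$ and
\begin{equation}\label{eq:family}
m_f(\zeta)\,\pi_\zeta(f)=f+\zeta e^*,\qquad m_f(-\zeta)\,\pi_\zeta(e)=e-\zeta f^*
\end{equation}
for every pure $f\in\n_-$, where $e=\sigma f$.
\end{thm}

\begin{proof}
Consider the differentials on $\F\otimes L(\la_\zeta)$. Conjugate them by the automorphism of
$\F$ that replaces $x_a$ by $x_a/m_a(\zeta)$, and hence $y_a$ by $m_a(\zeta)y_a$. Multiply the
second differential by $1-\zeta^2$. By \eqref{eq:signs} and \eqref{eq:m} we obtain
\[
\partial_\zeta=\sum_ay_a\,m_a(\zeta)f_a+\partial_0+\zeta\delta_0^*,\qquad
\delta_\zeta=\sum_ax_a\,m_a(-\zeta)e_a+\delta_0-\zeta\partial_0^* .
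\]
By Lemma~\ref{lem:kostant}(ii) and \eqref{eq:affine}, in weight $\la_\zeta-\beta$ these satisfy
\begin{equation}\label{eq:zetaK}
\partial_\zeta^2=0,\qquad\{\partial_\zeta,\delta_\zeta\}=\kappa-\zeta^2\ov\kappa,
\qquad\text{where }\kappa=\kappa_\beta(\la).
\end{equation}

Let $\beta$ run over the sums of positive roots. By induction on $\beta(z)$ we construct a
metric on $L_{\la-\beta}$ and, for all but finitely many $\zeta$, an identification of
$L_{\la-\beta}$ with $L(\la_\zeta)_{\la_\zeta-\beta}$. We require that \eqref{eq:family} holds
for the operators $f_a,e_a$ between the spaces constructed so far. The case $\beta=0$ is trivial.

Let $\beta\ne0$, and put $C_i=(\F^i\otimes L)_{\la-\beta}$ for $i\ge1$. These spaces involve only
weights that have been treated. So they are Hermitian, and they are identified with the
corresponding spaces for $L(\la_\zeta)$. Since $x_a$ and $e_a$ have opposite parities, the
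adjoint of $x_ae_a$ is $y_ae_a^*$, and similarly the adjoint of $y_af_a$ is $x_af_a^*$. Thus the
inductive hypothesis gives
\[
\partial_\zeta=\partial+\zeta\delta^*,\qquad\delta_\zeta=\delta-\zeta\partial^*
\]
between the spaces $C_i$ with $i\ge1$. By \eqref{eq:zetaK}, the hypotheses of
Lemma~\ref{lem:extend} hold for infinitely many $\zeta$, and hence identically. The complex is a
direct sum of two complexes according to parity, and we apply the lemma to each. We obtain a
Hermitian space $C_0$, a surjection $F:C_1\to C_0$ and an injection $E:C_0\to C_1$.

Comparing \eqref{eq:kahler} and \eqref{eq:zetaK} on $C_1$, we see that
$(E-\zeta F^*)(F+\zeta E^*)$ is equal to the composition
\[
C_1\xrightarrow{\ \partial_\zeta\ }L(\la_\zeta)_{\la_\zeta-\beta}
\xrightarrow{\ \delta_\zeta\ }C_1 .
\]
As $L(\la_\zeta)$ is irreducible and $\beta\ne0$, the first arrow is surjective and the second
is injective. Also $F+\zeta E^*$ is surjective and $E-\zeta F^*$ is injective for $\zeta=0$, and
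therefore for all but finitely many $\zeta$. For these $\zeta$ we have two factorizations of one
map into a surjection followed by an injection. They determine an isomorphism
$C_0\cong L(\la_\zeta)_{\la_\zeta-\beta}$, under which $\partial_\zeta=F+\zeta E^*$ and
$\delta_\zeta=E-\zeta F^*$.

The case $\zeta=0$ gives the metric on $L_{\la-\beta}$. It also shows that
$F(x_a\otimes v)=f_av$ and $Ev=\sum x_a\otimes e_av$. For general $\zeta$ we therefore get
\eqref{eq:family} for $f=f_a$, which completes the induction. The case of any pure $f$ follows by
linearity.
\end{proof}

\section{Nahm's equations}\label{sec:nahm}

This section is independent of Lie theory. We isolate the structure that a subalgebra inherits
from Theorem~\ref{thm:metric}, and we study its degeneration.

\subsection{Harmonic systems}
Consider a quiver in which only finitely many paths start at each vertex. Suppose that each
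vertex $\mu$ carries a finite dimensional Hermitian space $V_\mu$, and that each arrow
$a:\mu\to\nu$ carries maps $e_a:V_\mu\to V_\nu$ and $f_a:V_\nu\to V_\mu$, and a number
$\gamma_a\in\C$. Put $u_a=e_a$ and $v_a=f_a^*$. On $V_\mu$ define
\[
\Omega=\sum_av_a^*u_a,\qquad S=\sum_a(u_a^*u_a-v_a^*v_a),
\]
where the sums run over the arrows leaving $\mu$. Then
\[
\Omega(\zeta):=\sum_a(f_a+\zeta e_a^*)(e_a-\zeta f_a^*)=\Omega+\zeta S-\zeta^2\Omega^* .
\]
We call these data a \emph{harmonic system} if for every arrow, identically in $\zeta$,
\begin{equation}\label{eq:harmonic}
[\Omega(\zeta),\,e_a-\zeta f_a^*]=(\gamma_a-\zeta^2\ov\gamma_a)(e_a-\zeta f_a^*).
\end{equation}
In this section all brackets are ordinary commutators.

For an arrow $a:\mu\to\nu$, define operators on the Hermitian space
$\mathrm{Hom}(V_\mu,V_\nu)$ by $\bS X=[S,X]$ and $\bO X=[\Omega,X]-\gamma_aX$. Then $\bS$ is
self-adjoint, and $\bO^*X=[\Omega^*,X]-\ov\gamma_aX$. Comparing coefficients, we see that
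\eqref{eq:harmonic} means
\begin{equation}\label{eq:four}
\bO u_a=0,\quad\bO^*v_a=0,\quad P_a:=\bS u_a-\bO v_a=0,\quad Q_a:=\bS v_a+\bO^*u_a=0 .
\end{equation}
Let $N$ be the nilpotent part of $\Omega$. By the first two equations, $e_a$ and $f_a$ intertwine
the operators $\Omega$ up to adding a scalar. So they commute with $N$, and by \eqref{eq:M} they
preserve its monodromy filtration $M$. Let $\ov e_a$ and $\ov f_a$ be the induced maps on
$\gr^MV$.

\begin{thm}\label{thm:nahm}
In a harmonic system we have, for every vertex $\mu$,
\[
\gr^MV_\mu=\Big(\bigcap_a\ker\ov e_a\Big)\oplus\Big(\sum_a\im\ov f_a\Big),
\]
where $a$ runs over the arrows leaving $\mu$.
\end{thm}

The proof occupies the rest of this section.

\subsection{The flow}
We keep the metrics and the $\gamma_a$ fixed, and let the maps depend on a time $s$ according to
\begin{equation}\label{eq:flow}
u_a'=\bS u_a,\qquad v_a'=-\bS v_a .
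\end{equation}
Equivalently, $e_a'=[S,e_a]$ and $f_a'=[S,f_a]$. If $g'=Sg$ and $g(0)=1$, then
$e_a(s)=g\,e_a(0)g^{-1}$ and $f_a(s)=g\,f_a(0)g^{-1}$.

\begin{lem}\label{lem:flow}
A solution of \eqref{eq:flow} that starts at a harmonic system exists for all $s\ge0$ and remains
harmonic. On every $V_\mu$ it satisfies Nahm's equations
\begin{equation}\label{eq:nahm}
\Omega'=[S,\Omega],\qquad S'=2[\Omega,\Omega^*].
\end{equation}
\end{lem}

\begin{proof}
We use induction on the length of the longest path from $\mu$. So assume that the assertions
hold at the endpoints $\nu$ of the arrows $a$ leaving $\mu$. Put
$\mathcal E=\sum_a(\|u_a\|^2+\|v_a\|^2)$. Then
\[
\mathcal E'=2\sum_a\tr\big(u_a^*S_\nu u_a-v_a^*S_\nu v_a\big)-2\tr S_\mu^2
\ \le\ 2\max_\nu\|S_\nu\|\cdot\mathcal E .
\]
Hence $\mathcal E$ is bounded on bounded intervals, and the solution exists for all $s\ge0$.

Since the flow is a conjugation, we have $\Omega'=[S,\Omega]$, and the first two equations of
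\eqref{eq:four} persist. Write $\equiv$ for equality up to terms that are real linear in the
$P_a$ and $Q_a$, with coefficients continuous in $s$. On $V_\mu$ we have $S'=X+X^*$, where
\[
X=\sum_a(u_a^*\,\bS u_a+v_a^*\,\bS v_a)\equiv\sum_a(u_a^*\,\bO v_a-v_a^*\,\bO^*u_a)
=W-W^*+[\Omega,\Omega^*]
\]
and $W=\sum_au_a^*(\Omega_\nu-\gamma_a)v_a$. Thus $S'\equiv2[\Omega,\Omega^*]$, and so
$\bS'\equiv2[\bO,\bO^*]$. We also have $\bO'=[\bS,\bO]$ and $(\bO^*)'=-[\bS,\bO^*]$.
Differentiating, and using $\bO u_a=\bO^*v_a=0$, we find
\[
P_a'\equiv\bS P_a+2\bO Q_a,\qquad Q_a'\equiv-\bS Q_a+2\bO^*P_a .
\]
So the $P_a$ and $Q_a$ satisfy a homogeneous linear system of differential equations. They vanish
at $s=0$, and therefore for all $s$.
\end{proof}

\begin{lem}\label{lem:decay}
On every $V_\mu$ we have $S\to0$ as $s\to\infty$.
\end{lem}

\begin{proof}
Fix $s$. The map $(e_a-\zeta f_a^*)_a:V_\mu\to\bigoplus_aV_\nu$ intertwines $\Omega(\zeta)$ with
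the direct sum of the operators $\Omega_\nu(\zeta)-(\gamma_a-\zeta^2\ov\gamma_a)$, and
$\Omega(\zeta)$ vanishes on its kernel. By induction, every eigenvalue of $\Omega(\zeta)$ has the
form $c-\zeta^2\ov c$, where $c$ lies in a finite set that does not depend on $\zeta$. One list
$c_1,\dots,c_n$, with $n=\dim V_\mu$, therefore gives the characteristic polynomial for
infinitely many $\zeta$, and hence for all $\zeta$. In particular the $c_i$ are the eigenvalues
of $\Omega$. The coefficient of $\zeta^2$ in $\tr\Omega(\zeta)^2$ now gives
\[
y:=\|S\|^2=2\Big(\|\Omega\|^2-\sum_i|c_i|^2\Big).
\]
Henrici's inequality \cite{He} states that
$\|\Omega\|^2-\sum|c_i|^2\le\sqrt{(n^3-n)/12}\,\|[\Omega,\Omega^*]\|$ for any $n\times n$
matrix. On the other hand, \eqref{eq:nahm} gives
\[
y''=8\|[\Omega,\Omega^*]\|^2+8\|[S,\Omega]\|^2 .
\]
Hence $y''\ge Cy^2$ for some $C>0$.

Suppose that $y'>0$ at some time. From then on $y$ increases to infinity, and
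$\frac12y'^2-\frac C3y^3$ is nondecreasing. Eventually $y'\ge C_1y^{3/2}$ with $C_1>0$, so $y$
blows up in finite time. This contradicts Lemma~\ref{lem:flow}. So $y$ is nonincreasing. If its
limit were positive, then $y''\ge Cy^2$ would force $y'>0$ eventually. Hence $y\to0$.
\end{proof}

\subsection{The limit}

\begin{lem}\label{lem:convex}
Let $(\Omega_i,S_i)$, for $i=1,2$, be solutions of \eqref{eq:nahm} for $s\ge1$ on Hermitian
spaces $U_i$, with $S_i$ self-adjoint and tending to $0$. Suppose that $\phi(s):U_1\to U_2$
satisfies $\Omega_2\phi=\phi\,\Omega_1$ and $\phi'=S_2\phi-\phi S_1$. Then $\phi$ is bounded.
\end{lem}

\begin{proof}
We may assume that $\phi$ never vanishes. Put $\bO X=\Omega_2X-X\Omega_1$ and
$\bS X=S_2X-XS_1$. Then $\bS'=2[\bO,\bO^*]$, $\bO\phi=0$ and $\phi'=\bS\phi$. For
$p=\|\phi\|^2$ we get
\[
p'=2\tr(\phi^*\,\bS\phi),\qquad p''=4\|\bS\phi\|^2+4\|\bO^*\phi\|^2 .
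\]
By the Cauchy--Schwarz inequality $pp''\ge p'^2$, so $\log p$ is convex. Its derivative tends to
$0$, because $\bS\to0$. Hence $\log p$ is nonincreasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nahm}]
Let $e_a,f_a$ and $\Omega=\Omega_{\mathrm{ss}}+N$ denote the initial values. On each $V_\mu$
choose a second Hermitian metric as follows. Make the blocks of a Jordan decomposition of
$\Omega$ orthogonal. On each block, choose the metric so that $N^*$, $Y=[N^*,N]$ and $N$ form an
$\mf{sl}_2$-triple, with $[Y,N]=-2N$. The eigenspaces of $Y$ split $M$, and we use them to
identify $V_\mu$ with $\gr^MV_\mu$. Put
\[
\wt g=(2s)^{Y/2},\qquad
\wt\Omega=\wt g\,\Omega\,\wt g^{-1}=\Omega_{\mathrm{ss}}+\frac N{2s},\qquad
\wt S=\wt g'\,\wt g^{-1}=\frac Y{2s}.
\]
The pair $(\wt\Omega,\wt S)$ solves \eqref{eq:nahm} for the second metric, and $\wt S\to0$. By
Lemmas~\ref{lem:flow} and~\ref{lem:decay}, we may apply Lemma~\ref{lem:convex} to
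$\phi=g\wt g^{-1}$ and to its inverse. Both are therefore bounded. Along some sequence
$s\to\infty$, the map $\phi$ converges to an invertible map $\phi_\infty$ at the given vertex
$\mu$ and at the endpoints of the arrows leaving it.

Since $e_a$ preserves $M$, we have $\wt g\,e_a\wt g^{-1}\to\ov e_a$. Hence, along our sequence,
\[
e_a(s)=\phi\,(\wt g\,e_a\wt g^{-1})\,\phi^{-1}\longrightarrow
\phi_\infty\,\ov e_a\,\phi_\infty^{-1},
\]
and likewise for $f_a$. Pull back the original metrics to $\gr^MV$ by $\phi_\infty$. As $S\to0$,
we obtain
\[
\sum_a\ov e_a^{\,*}\,\ov e_a=\sum_a\ov f_a\,\ov f_a^{\,*}\qquad\text{on }\gr^MV_\mu .
\]
The kernel of the left side is $\bigcap\ker\ov e_a$. The kernel of the right side is the
orthogonal complement of $\sum\im\ov f_a$.
\end{proof}

\section{The branching theorem}\label{sec:branching}

In this section we combine Theorems~\ref{thm:metric} and~\ref{thm:nahm} to prove the Main
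Theorem, and we give its first applications.

\subsection{The canonical filtration}

\begin{thm}\label{thm:main}
Let $\g$ satisfy \textup{(A1)--(A3)}, and let $\kk$ be a compatible subalgebra with a
quasi-Casimir operator $\Omega$. Let $\la\in\h^*$, and suppose that $L=L(\la)$ is admissible for
$\kk$. Then the nilpotent part $N$ of $\Omega$ on $L$ commutes with $\kk$. If $M$ is its
monodromy filtration, then $\gr^ML$ is a direct sum of irreducible highest weight $\kk$-modules.
\end{thm}

\begin{proof}
Give $L$ the metric of Theorem~\ref{thm:metric}. Take the $\tk$-weights $\mu$ of $L$ as vertices
and the weight spaces as the $V_\mu$. Whenever $\mu$ and $\mu+\alpha_a$ are weights, draw an
arrow $\mu\to\mu+\alpha_a$, carrying the maps $\sqrt{w_a}\,e_a$ and $\sqrt{w_a}\,f_a$ and the
number $\gamma_a(\mu)$. The finiteness conditions hold by admissibility and by (A1) for $\kk$.

By \eqref{eq:family} and \eqref{eq:m} we have $\Omega(\zeta)=(1-\zeta^2)\pi_\zeta(\Omega)$. Apply
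\eqref{eq:quasi} to the action $\pi_\zeta$, and use \eqref{eq:affine}. This gives
\eqref{eq:harmonic} for infinitely many $\zeta$, and hence identically. So we have a harmonic
system. In particular $N$ commutes with $\kk$. By Theorem~\ref{thm:nahm}, the $\kk$-module
$W=\gr^ML$ satisfies
\[
W=W^{\kk_+}\oplus\kk_-W .
\]
By descending induction on weights, $W$ is generated by $W^{\kk_+}$. Consider the submodule
generated by a homogeneous weight vector in $W^{\kk_+}$. Any singular vector of lower weight in
it lies in $\kk_-W$, and hence is zero. So this submodule is irreducible.
\end{proof}

The \emph{Loewy length} of a module is the least length of a filtration with completely
reducible layers. The characterization in (iii) below is in the spirit of the weight filtrations
of \cite{HKKP}.

\begin{prop}\label{prop:loewy}
Keep the hypotheses of Theorem~\ref{thm:main}.
\begin{itemize}
\item[(i)] The operator $N$ vanishes on every subquotient of $L$ of Loewy length at most $2$. In
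particular, $L$ is completely reducible over $\kk$ if and only if $N=0$.
\item[(ii)] A direct summand of $L$ on which $N^r\ne0=N^{r+1}$ has Loewy length $2r+1$. If no
power of $N$ vanishes on a summand, its Loewy length is infinite.
\item[(iii)] Let $(F_j)_{j\in\Z}$ be an increasing filtration of $L$ by $\kk$-submodules, finite
on each weight space, with completely reducible layers. Then
\[
\sum_jj^2\dim\gr^F_jL_\mu\ \ge\ \sum_jj^2\dim\gr^M_jL_\mu
\]
for every $\tk$-weight $\mu$. Equality holds for all $\mu$ only if $F=M$.
\end{itemize}
\end{prop}

\begin{proof}
(i) The operator $\Omega$, and hence $N$, preserves every submodule. On an irreducible
subquotient $N$ is a locally nilpotent endomorphism, so it is zero. Let $Y\subset X$ with $Y$ and
$X/Y$ completely reducible. Then $N$ induces a homomorphism $X/Y\to Y$. A singular weight vector
of $X/Y$ is killed by $\Omega$, so it lifts to a vector $v$ in the generalized kernel of
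$\Omega$. Now $Nv$ is a singular vector of $Y$, and
$Nv=\Omega v=\sum w_af_ae_av$ lies in $\kk_-Y$. As $Y$ is completely reducible, $Nv=0$. These
vectors $v$ generate $X$ modulo $Y$, so $N=0$ on $X$. The last assertion follows from this and
Theorem~\ref{thm:main}.

(ii) By (i), $N$ lowers any filtration with completely reducible layers by two steps. This gives
the lower bounds. The filtration $M$ gives the upper bound.

(iii) Any two finite filtrations of $L_\mu$ have a common splitting. Let $Y_M$ and $Y_F$ be the
commuting grading operators of such a splitting, and put $Z=Y_F-Y_M$. Let $U_j$ be the
$j$-eigenspace of $Y_M$, and let $N_0$ be the component of $N$ of $Y_M$-degree $-2$. By (i), all
components of $N$ have $Y_F$-degree at most $-2$. So $N_0$ does not raise the eigenvalues of $Z$.
For $j>0$, the map $N_0^j:U_j\to U_{-j}$ is bijective, and hence
$\tr(Z|U_j)\ge\tr(Z|U_{-j})$. It follows that $\tr(Y_MZ)\ge0$, and
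\[
\tr Y_F^2\ge\tr Y_M^2+\tr Z^2 .
\]
This is the inequality, and equality forces $Z=0$.
\end{proof}

By (iii), the filtration $M$ depends only on the $\kk$-module $L$. We call it the
\emph{canonical filtration}. The Main Theorem is now proved.

\subsection{Kac--Moody algebras and basic Lie superalgebras}\label{sec:first}

\begin{cor}\label{cor:cases}
The conclusions of Theorem~\ref{thm:main} and Proposition~\ref{prop:loewy} hold, with
$\Omega=\sum f_ae_a$, in the following cases.
\begin{itemize}
\item[(i)] The algebra $\g$ is as in \ref{sec:examples}\textup{(a)} or \textup{(b)}, $\kk$ is
any $\tau$-stable subalgebra containing $\h$, and $L$ is any irreducible highest weight module.
\item[(ii)] The algebra $\g$ is as in \ref{sec:examples}\textup{(b)}, and $L$ is any finite
dimensional irreducible module. The subalgebra $\kk$ is $\tau$-stable, it has a purely even
Cartan subalgebra, and $\kk_{\bar0}=(\kk\cap\g^+)\oplus(\kk\cap\g^-)$.
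\end{itemize}
\end{cor}

\begin{proof}
In (i), $\kk_-$ is spanned by homogeneous root vectors. These are pure, and we take $z_\kk=z$.

In (ii), choose a $\tau$-stable Cartan subalgebra $\tk$ of $\kk_{\bar0}$, and extend it to a
$\tau$-stable Cartan subalgebra $\h$ of $\g_{\bar0}$. The form is definite on each of
$\tk\cap\g^\pm$, so it is nondegenerate on $\tk$. Choose $z_\kk\in\tk\cap\h_\R$ regular in $\kk$,
and a regular $z\in\h_\R$ close to it. For the resulting Borel subalgebra, $\kk$ is compatible
and $L$ is a highest weight module.

In both cases $L$ is admissible and Lemma~\ref{lem:quasi} applies.
\end{proof}

For $\osp(M|2n)$, part (ii) includes the block diagonal subalgebras. After conjugation it also
includes the sum of any semisimple subalgebra of $\mf{so}(M)$ and any semisimple subalgebra of
$\mf{sp}(2n)$.

\subsection{The Kazhdan--Lusztig conjecture}
Let $\g$ be a semisimple Lie algebra. Let $L$ be an irreducible module in a regular integral
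block of category $O$, and let $s$ be a simple reflection. Suppose that the translation $L'$ of
$L$ to the $s$-wall is nonzero. Then $L'$ is irreducible. Let $\theta_sL$ be the translation of
$L'$ back to the regular block. Its socle and its head are isomorphic to $L$, and
$[\theta_sL:L]=2$; see \cite[Section 7.14]{Hu}. These facts do not depend on the
Kazhdan--Lusztig conjecture. Vogan \cite{V} showed that the conjecture is equivalent to the
following statement, which is therefore known by \cite{BB1,BK}.

\begin{cor}\label{cor:vogan}
The module $\mathrm{rad}\,\theta_sL/\mathrm{soc}\,\theta_sL$ is completely reducible.
\end{cor}

\begin{proof}
The module $\theta_sL$ is a direct summand of $L'\otimes E$, where $E$ is irreducible and finite
dimensional. Apply Theorem~\ref{thm:main} to the diagonal subalgebra of $\g\oplus\g$. As
$\theta_sL$ is not completely reducible, $N$ is a nonzero nilpotent endomorphism of it. The image
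of $N$ is a proper submodule whose head and socle are $L$, so it is the socle. The kernel of $N$
is then the radical, and the module in question is $\gr_0^M\theta_sL$.
\end{proof}

\section{Cosets and conformal embeddings}\label{sec:cosets}

In this section we apply the branching theorem to affine subalgebras. If $\kk$ has several
factors, its Sugawara operator need not be part of a central Casimir operator of $\wh\kk$. It
always gives a quasi-Casimir operator, and so no hypothesis on the levels is required.

\subsection{Cosets}
Let $\g$ be simple, as in \ref{sec:examples}(c). Let $\kk=\bigoplus_j\kk_j$ be a subalgebra which
is an orthogonal sum of $\tau$-stable ideals. We assume that each $\kk_j$ is a simple Lie
algebra, a basic simple Lie superalgebra, or even and abelian, and that its even part is the sum
of its intersections with $\g^+$ and $\g^-$. If $\g$ is a Lie algebra, every semisimple
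subalgebra and every reductive subalgebra of maximal rank is conjugate to such a $\kk$.

Put $\wh\kk=\kk[t,t^{-1}]\oplus\C K\oplus\C d$. A $\wh\g$-module is \emph{ordinary} if $d$ acts
diagonalizably, with finite dimensional eigenspaces and with eigenvalues in $c-\Z_{\ge0}$ for
some $c\in\C$. Choose homogeneous bases of $\kk_j$ with $(u_i,u^l)=\delta_{il}$, and let $2h_j$
be the eigenvalue of $\sum u^iu_i$ on $\kk_j$. It is real, because this operator commutes with
$\tau$. On a module of level $\ell$, the Sugawara zero modes
\[
T_j=\sum_i(u^i)_0(u_i)_0+2\sum_{n>0}\sum_i(u^i)_{-n}(u_i)_n
\]
commute with each other. The operator $T_j$ commutes with $\kk_i[t,t^{-1}]$ for $i\ne j$, and
\begin{equation}\label{eq:sugawara}
[T_j,x_n]=-2n\kappa_j\,x_n\quad(x\in\kk_j),\qquad\text{where }\kappa_j=\ell+h_j .
\end{equation}
Let $N_j$ be the nilpotent part of $T_j$. By \eqref{eq:sugawara}, it commutes with $\wh\kk$.

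\begin{thm}\label{thm:coset}
Let $L$ be an irreducible ordinary $\wh\g$-module of any level $\ell\in\C$. Put
$N=\sum_jw_jN_j$, where all $w_j>0$.
\begin{itemize}
\item[(i)] The monodromy filtration of $N$ does not depend on the $w_j$, and its layers are
completely reducible $\wh\kk$-modules.
\item[(ii)] A direct summand on which $N^r\ne0=N^{r+1}$ has Loewy length $2r+1$.
\item[(iii)] The module $L$ is completely reducible over $\wh\kk$ if and only if every $T_j$ is
diagonalizable on $L$.
\end{itemize}
\end{thm}

\begin{proof}
Choose $\tk\subset\h$, $z_\kk$ and $z$ as in the proof of Corollary~\ref{cor:cases}(ii). Replace
$z$ and $z_\kk$ by $z+Rd$ and $z_\kk+Rd$, with $R$ large. Then $\wh\kk$ is a compatible
subalgebra of $\wh\g$, and $L$ is a highest weight module. The eigenvalues of the original
$z_\kk$ on the $n$th eigenspace of $d$ grow at most linearly in $n$. So $L$ is admissible when
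$R$ is large enough.

Take a basis of $\wh\kk_-$ adapted to the ideals $\kk_j$, and let $\Omega_j$ be the sum of the
$f_ae_a$ belonging to $\kk_j$. Then $T_j-2\Omega_j$ is a real quadratic function of the
$\tk$-weight. The level is the value of the weight on $K$. So \eqref{eq:sugawara} shows that
$2\sum w_j\Omega_j$ is a quasi-Casimir operator. Its nilpotent part is $N$. Now (i) and (ii)
follow from Theorem~\ref{thm:main} and Proposition~\ref{prop:loewy}.

If all $N_j$ vanish, then $L$ is completely reducible by (i). Conversely, each $N_j$ preserves
every irreducible submodule, and it acts there by zero.
\end{proof}

When the $\kappa_j$ are real, nonzero and of one sign, we may take $w_j=1/(2|\kappa_j|)$. Then
$N$ is, up to sign, the nilpotent part of the energy operator $-d-\sum T_j/(2\kappa_j)$ of the
coset. So in this case the Loewy length is $2r+1$ exactly when the largest Jordan block of the
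coset energy operator has size $r+1$.

\begin{cor}
Let $L$ be the simple affine vertex superalgebra of $\g$ at level $\ell$, and let
$U=U(\wh\kk)\mathbf 1$ be the vertex subalgebra generated by $\kk$. Then the maximal proper
graded ideal of $U$ is $U\cap\im N$.
\end{cor}

\begin{proof}
The vacuum spans an eigenspace of $d$. Hence $N\mathbf 1=0$ and $\mathbf 1\notin M_{-1}$, and
$U\subset\ker N\subset M_0$. The image of $U$ in $\gr_0^ML$ is a nonzero highest weight module.
It is completely reducible, and therefore irreducible. Finally,
$\ker N\cap M_{-1}=\ker N\cap\im N$.
\end{proof}

\subsection{Conformal embeddings}
Suppose that $\ell$ is real and that all $\kappa_j$ are nonzero. The embedding of $\kk$ is
\emph{conformal} if $\g$ and $\kk$ have the same Sugawara vector in the simple affine vertex
superalgebra of level $\ell$ (cf.\ \cite{A1}). On an irreducible ordinary module $L$ over this
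vertex superalgebra, $\sum T_j/(2\kappa_j)$ then differs from $-d$ by a scalar. Let $\kk_>$ and
$\kk_<$ be the sums of the $\kk_j$ with $\kappa_j>0$ and $\kappa_j<0$, respectively.

\begin{thm}\label{thm:conformal}
For a conformal embedding and $L$ as above, the canonical filtrations of $L$ over $\wh\kk$,
$\wh\kk_>$ and $\wh\kk_<$ coincide. The three Loewy lengths are equal, and they are odd or
infinite. In particular, if $L$ is completely reducible over one of the three algebras, then it
is completely reducible over all of them.
\end{thm}

\begin{proof}
As $\sum T_j/\kappa_j$ is diagonalizable, we have $\sum N_j/\kappa_j=0$. This means that
\[
\sum_{\kappa_j>0}\frac{N_j}{|\kappa_j|}=\sum_{\kappa_j<0}\frac{N_j}{|\kappa_j|}
=\frac12\sum_j\frac{N_j}{|\kappa_j|}.
\]
Apply Theorem~\ref{thm:coset} to $\kk_>$, $\kk_<$ and $\kk$.
\end{proof}

\begin{example}
Consider the conformal embedding $\mf{sl}_2\oplus\mf{so}_8\subset\mf{sp}_{16}$ at level
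$-\frac12$. In the usual normalizations the two factors have levels $-4$ and $-2$, so
$\kk_<=\mf{sl}_2$ and $\kk_>=\mf{so}_8$. It is shown in \cite{A2} that the simple affine vertex
algebra $L$ is not completely reducible over $\wh\kk$. By Theorem~\ref{thm:conformal}, it is not
completely reducible over either factor separately, and its Loewy length over each is at least
$3$. By Theorem~\ref{thm:coset}, the Sugawara operators $L_0$ of both factors have nontrivial
Jordan blocks, although their sum is diagonalizable. The monodromy filtration of either one has
completely reducible layers over $\wh\kk$.
\end{example}

\end{document}
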